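\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\def\Z{\mathbb Z}\def\N{\mathbb N}\def\F{\mathbb F}\def\E{\mathbb E}\def\U{\mathbb U}
\def\P{\mathcal P}\def\cC{\mathcal C}\def\cS{\mathcal S}\def\cQ{\mathcal Q}\def\cM{\mathcal M}
\def\fm{\mathfrak m}\def\eps{\varepsilon}\def\hgt{\operatorname{ht}}
\def\bx{\boldsymbol x}\def\by{\boldsymbol y}\def\bz{\boldsymbol z}\def\bb{\boldsymbol b}
\def\bu{\boldsymbol u}\def\bi{\boldsymbol i}\def\bj{\boldsymbol j}

\begin{document}
\title{A power saving in the Furstenberg--S\'ark\"ozy theorem for polynomials in any number of prime variables}
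\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h\in\Z[x_1,\dots,x_\ell]$ have degree $k$, and suppose that its values at primes include a nonzero multiple of every positive integer. We show that a subset of $\{1,\dots,N\}$ with no nonzero difference $h(p_1,\dots,p_\ell)$ has $O_h(N^{1-c})$ elements, where $c=(2k)^{-C}$ and $C$ is absolute. The hypothesis is necessary, and no nonsingularity is assumed. We also show that $C$ cannot be less than $2$.
\end{abstract}
\maketitle

\section{Introduction}

For $X\subseteq\Z$, let $D(X,N)$ be the largest size of a set $A\subseteq[N]=\{1,\dots,N\}$ with $(A-A)\cap X\subseteq\{0\}$. Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} proved that $D(X,N)=o(N)$ when $X$ is the set of squares, and S\'ark\"ozy did the same for $\P-1$, where $\P$ denotes the primes. Such a conclusion requires $X$ to contain a nonzero multiple of every $d\in\N$, as the sets $d\N\cap[N]$ show. For polynomial values this is usually ensured as follows.

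\begin{definition}
A nonzero $h\in\Z[x_1,\dots,x_\ell]$ is \emph{intersective} if it has a root in $\Z_p^\ell$ for every prime $p$, and \emph{$\P$-intersective} if it has a root in $\U_p=(\Z_p^\times)^\ell$ for every $p$. It is \emph{Deligne} if its top-degree form defines a smooth projective hypersurface.
\end{definition}

Building on \cite{Rice,BM,DR1}, Doyle and Rice treated prime inputs for a class of polynomials that they call \emph{$\P$-Deligne}. These are Deligne and $\P$-intersective, and the converse holds when $\ell\ne2$.

\begin{theorem}[{\cite[Theorem 1.5]{DR}}]\label{old}
If $h$ is $\P$-Deligne of degree $k\ge2$, then for some $c=c(h)>0$,
$$D(h(\P^\ell),N)\ll_h\begin{cases}N(\log N)^{-c\log\log\log N}&\ell=1,\\ N\exp\big(-c(\log N)^{1/(2(k-1)^2+6)}\big)&\ell=2,\\ N\exp\big(-c(\log N)^{1/4}\big)&\ell\ge3.\end{cases}$$
\end{theorem}

Much more is now known in one variable. Green \cite{Green} obtained a power saving for $\P-1$. Green and Sawhney \cite{GS} proved the bound $N\exp(-c\sqrt{\log N})$ for squares, and Adajar et al.\ \cite{Ada} extended their method to intersective polynomials. Three recent preprints of OpenAI give power savings: for squares \cite{O1}, for intersective $h\in\Z[x]$ with an exponent depending on the degree \cite{O2}, and for $\P$-intersective $h\in\Z[x]$ at prime inputs \cite{O3}. In \cite{O3} the exponent depends on $h$, and the proof uses a companion theorem that Dirichlet $L$-functions have no zeros in $\Re s>7/8$. For general $h$ in $\ell\ge2$ variables we know of no improvement on Theorem \ref{old}, or on its analog for integer inputs in \cite{DR1}.

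Our main result gives a power saving whenever $D(h(\P^\ell),N)=o(N)$ is possible.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $h\in\Z[x_1,\dots,x_\ell]$ have degree $k\ge1$. If $h(\P^\ell)$ contains a nonzero multiple of every positive integer, and in particular if $h$ is $\P$-intersective, then
$$D(h(\P^\ell),N)\ll_h N^{1-c_k},\qquad c_k=(2k)^{-C}.$$
\end{theorem}

Since neither $\ell$ nor the singularities of $h$ matter, integer inputs are a special case.

\begin{corollary}\label{int}
If $h\in\Z[x_1,\dots,x_\ell]$ is intersective of degree $k$, then $D(h(\N^\ell),N)\ll_hN^{1-c_k}$.
\end{corollary}

\begin{proof}
Let $\bb\in\{0,1\}^\ell$ be congruent modulo $2$ to a $2$-adic root. Every element of $2\Z_p$ is a sum of two units, so $h(\bx+\by+\bb)$ is $\P$-intersective in $2\ell$ variables.
\end{proof}

\begin{rem}
Even Corollary \ref{int} cannot be reduced to one variable by substitution. The polynomial $x_1^2+x_2^2+x_3^2+21$ is $\P$-intersective and has no real zero, whereas every intersective polynomial in one variable has a real zero, by Chebotarev's theorem. Also, the hypothesis of Theorem \ref{main} is strictly weaker than $\P$-intersectivity, as $x_1-x_2+1$ shows.
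\end{rem}

In one variable the greedy algorithm gives sets of size $\gg N^{1-1/k}$, and one might hope for a saving of about $1/k$ in general. This fails by a power of $k$, even for Deligne polynomials.

\begin{theorem}\label{lower}
Let $\ell\ge2$ and let $k$ be large in terms of $\ell$. There is a Deligne, $\P$-intersective $h\in\Z[x_1,\dots,x_\ell]$ of degree $k$ with
$$D(h(\P^\ell),N)\ge D(h(\Z^\ell),N)\gg_hN^{1-c},\qquad c\ll_\ell k^{-2+2/(\ell+1)}\log k.$$
\end{theorem}

Thus the best exponent in Theorem \ref{main} lies between $(2k)^{-C}$ and $k^{-2+o(1)}$. We do not determine it, and our value of $C$ is very large.

The proof of Theorem \ref{main} follows the scheme introduced in \cite{O1} and used in \cite{O2,O3}. Reflection positive laws on tuples of residues define a seminorm, the seminorm is applied to a Fourier lift of $A$, and a signed kernel supported on the forbidden differences yields a recurrence. Sections \ref{lawsec}, \ref{mainsec} and \ref{consec} adapt that work, although we prove everything we use from it. There are three main changes.
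\begin{enumerate}[(i)]
\item The argument of \cite{O3} needs a cycle of admissible differences at every prime, so its tuple size depends on $h$. We match progressions in pairs instead, and one tuple size serves for all $h$.
\item We reweight the primes so that they are exactly equidistributed to all moduli up to a small power of $N$. As in \cite{Green}, the input is a classical log-free density estimate. No zero-free half-plane is needed.
\item Our local and exponential sum estimates hold for arbitrary singular polynomials, with exponents independent of $\ell$.
\end{enumerate}
Theorem \ref{lower} combines Ruzsa's digit construction \cite{Ruz} and Krachun's idea of adding ranks over several primes \cite{Kra} with a polynomial that has a different singular point for each prime.

\section{Preliminaries}

Suppose $0\ne h(\boldsymbol p_d)\equiv0\pmod{d!}$ with $\boldsymbol p_d\in\P^\ell$ for each $d$. Along a subsequence, each coordinate of $\boldsymbol p_d$ is either constant, or tends to infinity and converges in $\widehat\Z=\prod_p\Z_p$, necessarily to a unit. Substituting the constant coordinates into $h$ gives a $\P$-intersective polynomial of degree at most $k$. So it suffices to prove Theorem \ref{main} for $\P$-intersective $h$, and we fix such an $h$ until Section \ref{lowsec}.

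By splitting $A$ into residue classes we may assume that the coefficients of $h$ have no common factor. Write $\bx'=(x_2,\dots,x_\ell)$. After relabeling the variables and changing the sign of $h$, we may also assume that
\begin{equation}\label{lead}
h(\bx)=g(\bx')x_1^{k_1}+\text{lower powers of }x_1,\qquad k_1\ge1,
\end{equation}
where the top-degree form of $g$ takes a value $g_0>0$ somewhere in $(1,2)^{\ell-1}$.

We write $e(t)=e^{2\pi it}$. Averages $\E$, norms and Fourier coefficients on finite sets refer to the uniform probability measure. We take $N$ large in terms of $h$. Implied constants may depend on $h$ and $\eps$, except that those in Section \ref{primesec} and in expressions $(2k)^{O(1)}$ are absolute. A prime is \emph{small} if it is at most $P_0=(2k)^{C_0}$ and \emph{large} otherwise, where $C_0$ is a sufficiently large absolute constant.

\subsection{Auxiliary polynomials and regular classes}
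Fix a root $\bz_p\in\U_p$ for each $p$. For $j\ge0$ write
$$h(\bz_p+p^j\bx)=p^{\kappa_p(j)}h_{p,j}(\bx),$$
where $h_{p,j}\in\Z_p[\bx]$ has a unit coefficient. These are local versions of the auxiliary polynomials of \cite{Luc,DR}, except that we divide by the whole content. As $h_{p,j}$ has no constant term, $1\le\kappa_p(j+1)-\kappa_p(j)\le k$. Also $\kappa_p(0)=0$. Hence $\lambda(d)=\prod_pp^{\kappa_p(v_p(d))}$ satisfies
\begin{equation}\label{lam}
\lambda(d)r\mid\lambda(dr)\mid\lambda(d)r^k\qquad(d,r\in\N).
\end{equation}

\begin{definition}
For $m\ge1$, a class $s+p^m\Z_p$ is \emph{regular} if its Haar probability measure is the image under $h$ of a probability measure on $\U_p$ invariant under translation by $p^m\Z_p^\ell$. A class modulo $M$ is regular if it is regular modulo each $p^m\,\|\,M$.
\end{definition}

By conditioning, a subclass $s'+p^{m'}\Z_p$ of a regular class is regular. Now suppose that $\bx\in\U_p$, $1\le t\le m$, and
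\begin{equation}\label{hensel}
h(\bx+p^t\by)=s+p^mf(\by),\quad\text{where $f\in\Z_p[\by]$ has degree exactly $1$ modulo $p$.}
\end{equation}
By Hensel's lemma, $f$ is a measure-preserving bijection in one of the variables when the others are fixed. So $h$ maps Haar measure on $\bx+p^t\Z_p^\ell$ to Haar measure on $s+p^m\Z_p$, and that class is regular.

\begin{lemma}\label{local}
\begin{enumerate}[(i)]
\item For every $p$ and $j\ge1$, the set $p^{\kappa_p(j)}\Z_p$ contains a regular class modulo $p^{\kappa_p(j+5k)}$.
\item For large $p$ and $j\ge0$, there is $w_{p,j}:\F_p\to[0,2k]$ of mean $1$, with nontrivial Fourier coefficients at most $4kp^{-1/2}$ in size, such that $p^{\kappa_p(j)}(s+p\Z_p)$ is regular whenever $w_{p,j}(s)>0$.
\item For large $p$, the image $\rho_p$ under $h$ of Haar measure on $\U_p$ has nontrivial Fourier coefficients at most $p^{-1/8}$ in size.
\end{enumerate}
\end{lemma}

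\begin{proof}
(i) Let $\gamma$ be the least valuation taken on $\Z_p^\ell$ by a first partial derivative of $h_{p,j}$, and let it be attained at $\bb$. Some partial derivative has a coefficient of valuation less than $k$. By Newton's interpolation formula, $p^\gamma$ divides $(k-1)!$ times this coefficient, so $\gamma<2k$. Taylor's formula gives \eqref{hensel} with $\bx=\bz_p+p^j\bb$, $t=j+\gamma+1$ and $m=\kappa_p(j)+2\gamma+1\le\kappa_p(j+5k)$.

(ii) We discard critical points, as in \cite{DR1}. Since $p>k$, some $\partial_ih_{p,j}$ is nonzero modulo $p$. Let $\mathcal A$ be the set of $\bb\in\F_p^\ell$ with $\bz_p+p^j\bb\in\U_p$ and $\partial_ih_{p,j}(\bb)\ne0$. Let $w_{p,j}$ be the density of $h_{p,j}(\bb)\in\F_p$ for uniform $\bb\in\mathcal A$. A line in direction $i$ that meets $\mathcal A$ has at most $k$ points outside $\mathcal A$, and $h_{p,j}$ is nonconstant on it. Hence $w_{p,j}\le kp/(p-k)$, and by Weil's bound its nontrivial Fourier coefficients are at most $(k\sqrt p+k)/(p-k)$. Each $\bb\in\mathcal A$ gives \eqref{hensel} with $t=j+1$ and $m=\kappa_p(j)+1$.

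(iii) Take $j=0$. By the Schwartz--Zippel lemma, the classes $\bz_p+\bb$ with $\bb\in\mathcal A$ cover all but a proportion $k/(p-1)$ of $\U_p$. By \eqref{hensel}, Haar measure on their union is mapped to the measure on $\Z_p$ with density $w_{p,0}$. Now use (ii).
\end{proof}

\subsection{Counting primes with weights}\label{primesec}
We use the classical zero-free region and Bombieri's density estimate in the following form.

\begin{lemma}[{\cite[\S6, Th\'eor\`eme 14]{Bom}}]\label{bom}
There are $c_1,c_2>0$ such that for large $T$, the $L$-functions of primitive characters of conductor at most $T$ have between them at most one zero with $\Re s\ge1-c_1/\log T$ and $|\Im s|\le T$. Such a zero $\beta_1$ is real and simple, belongs to a real character $\chi_1$ of conductor $q_1>1$, and satisfies $1-\beta_1\gg1/q_1$. Put $\eta=(1-\beta_1)\log T$ if it exists and $\eta=1$ otherwise. For $1/2\le\alpha\le1$, the number of other zeros with $\Re s\ge\alpha$ and $|\Im s|\le T$ is $O(\eta T^{c_2(1-\alpha)})$.
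\end{lemma}

Fix a smooth $\phi:\mathbb R\to[0,1]$, supported in $[-7,7]$, with $\sum_{i\in\Z}\phi(u+10i)=1$. For large $x$, define a measure on the primes by
$$\fm_x^0(f)=\frac1{10}\sum_pf(p)\,\phi\Big(\log\frac px\Big)\frac{\log p}p.$$
A \emph{twisted character} is a function $\psi(p)=\chi(p)e\big(\frac j{10}\log\frac px\big)$ with $\chi$ primitive and $j\in\Z$. Its \emph{height} is $\hgt\psi=(1+|j|)\operatorname{cond}\chi$. All conductors below are smaller than the primes in the support, so we identify a product of characters with the primitive character inducing it. Height is then submultiplicative.

\begin{lemma}\label{weights}
There is $c_0\in(0,1)$ such that for large $x$ and $1\le Q^3\le x^{c_0}$ there is a probability measure $\fm_x=\big(\sum_{\hgt\psi\le Q^3}c_\psi\psi\big)\fm_x^0$, with $\sum|c_\psi|\ll Q^2$, satisfying
$$\fm_x(\psi)=0\quad\text{if }1<\hgt\psi\le Q,\qquad\text{and}\qquad\sum_{\hgt\psi\le x^{c_0}}|\fm_x(\psi)|\le3.$$
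\end{lemma}

\begin{proof}
Apply Lemma \ref{bom} with $T=x^{4c_0}$. Put $\vartheta=x^{\beta_1-1}$, or $\vartheta=0$ if $\beta_1$ does not exist. In both cases $1-\vartheta\gg\eta\gg1/T$. The function $\tilde\phi(s)=\frac1{10}\int\phi(u)e^{su}du$ and its derivative decay rapidly in vertical strips, and $\tilde\phi(\pi ij/5)=1_{j=0}$. For $\hgt\psi\le T^{1/2}$ and small $c_0$, the explicit formula gives
$$\fm_x^0(\psi)=1_{\psi=1}-\sum_\rho x^{\rho-1}\tilde\phi(\rho-1+\pi ij/5)+O(T^{-10}),$$
where $\rho$ runs over the zeros of $L(s,\chi)$ with $\Re\rho\ge1/2$ and $|\Im\rho|\le T$. Summed in absolute value over $\psi$, the zeros other than $\beta_1$ contribute
$$\ll\sum_\chi\sum_{\rho\ne\beta_1}x^{\Re\rho-1}\ll\eta\sum_{m\ge1}\exp\Big(c_1c_2(m+1)-\frac{c_1m}{4c_0}\Big),$$
which is an arbitrarily small multiple of $\eta$ when $c_0$ is small. Also $\sum_j|\tilde\phi(\beta_1-1+\pi ij/5)-1_{j=0}|\ll1-\beta_1=\eta/\log T$. Therefore
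\begin{equation}\label{gal}
\sum_{\hgt\psi\le x^{2c_0}}\big|\fm_x^0(\psi)-1_{\psi=1}+\vartheta1_{\psi=\chi_1}\big|\le\frac{1-\vartheta}4.
\end{equation}
If $\beta_1$ exists and $q_1\le Q^2$, put $\fm'=(1-\vartheta^2)^{-1}(1+\vartheta\chi_1)\fm_x^0$, and note that $(1-\vartheta^2)^{-1}\ll Q^2$. Otherwise put $\fm'=\fm_x^0$. In either case $\fm'\ge0$, and \eqref{gal} gives
$$\sum_{\hgt\psi\le Q^2}|\fm'(\psi)-1_{\psi=1}|\le\frac14,\qquad\sum_{\hgt\psi\le Qx^{c_0}}|\fm'(\psi)|\le\frac94.$$
By the first bound, the matrix $(\fm'(\psi\overline{\psi'}))$, indexed by twisted characters of height at most $Q$, is within $1/4$ of the identity as an operator on $\ell^1$. Inverting it, we find $f=\sum_{\hgt\psi'\le Q}b_{\psi'}\overline{\psi'}$ with $\sum|b_{\psi'}-1_{\psi'=1}|\le1/3$ and $\fm'(f\psi)=1_{\psi=1}$ for $\hgt\psi\le Q$. By conjugation, $\Re f$ satisfies the same equations, and $\Re f\ge2/3$. Take $\fm_x=(\Re f)\fm'$. The last assertion follows from the second bound above.
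\end{proof}

\subsection{Tuple laws}\label{lawsec}
Let $V=(\Z/6\Z)^{11}$ and $n=|V|$, and put $v_0=(0,\dots,0)$ and $v_1=(2,\dots,2)$. A \emph{half} of $\Z/6\Z$ is a set $T=\{t,t+1,t+2\}$. The reflection $u\mapsto2t-1-u$ exchanges it with its complement. A \emph{cut} of $V$ consists of a set $V_+$, obtained by restricting one coordinate to a half, and the corresponding reflection $\tau$ of that coordinate. Its \emph{fold} is the map $V\to V_+$ equal to the identity on $V_+$ and to $\tau$ elsewhere.

\begin{definition}
Let $\Omega$ be a finite abelian group. A \emph{law} is a probability measure $\mu$ on $\Omega^V$ that is invariant under adding the same element to every entry. In particular each entry is uniform. For real functions $f_v$ on $\Omega$, put
$$\Lambda_\mu((f_v))=\int\prod_{v\in V}f_v(y_v)\,d\mu(y).$$
The law is \emph{reflection positive} if, for every cut, the bilinear form $\int G((y_v)_{v\in V_+})G'((y_{\tau v})_{v\in V_+})\,d\mu$ is symmetric and positive semidefinite. A law on $\F_p^V$ is \emph{mixing} if
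$$\Big|\int f(y_v)G\,d\mu\Big|\le p^{-1/8}\|f\|_2\|G\|_{L^2(\mu)}$$
whenever $v\in V$, $\E f=0$, and $G$ depends only on the entries other than $y_v$.
\end{definition}

A product of reflection positive laws is reflection positive, since its bilinear forms are tensor products. The next lemma is the chessboard estimate of \cite{FILS}.

\begin{lemma}\label{chess}
If $\mu$ is reflection positive, then $\|f\|_\mu=\Lambda_\mu(f,\dots,f)^{1/n}$ is a seminorm and $|\Lambda_\mu((f_v))|\le\prod_v\|f_v\|_\mu$. Averaging over translates does not increase this seminorm, so $|\E f|\le\|f\|_\mu$.
\end{lemma}

\begin{proof}
By homogeneity it suffices to show $|\Lambda_\mu((f_v))|\le1$ when all $\|f_v\|_\mu\le1$. Choose $\iota:V\to V$ maximizing $|\Lambda_\mu((f_{\iota(v)}))|$. By Cauchy--Schwarz, $\iota\circ\pi$ is also a maximizer for each fold $\pi$. Folding $\Z/6\Z$ onto $\{0,1,2\}$, then $\{5,0,1\}$, then $\{4,5,0\}$ sends everything to $0$. So some maximizer is constant, and the maximum is at most $1$. The triangle inequality follows by expanding $\|f+f'\|_\mu^n$, and the last assertion follows from translation invariance.
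\end{proof}

We prove the following in Section \ref{consec}.

\begin{proposition}\label{laws}
For each large $p$ and $j\ge0$ there is a reflection positive, mixing law on $\F_p^V$ of the form
$$\mu_{p,j}=(1-\delta_{p,j})\mu_{p,j}^++\delta_{p,j}\mu_{p,j}^-,\qquad0\le\delta_{p,j}\le p^{-2},$$
where $\mu^\pm_{p,j}$ are laws, $\mu_{p,j}^+$ is mixing, and $w_{p,j}(y_{v_1}-y_{v_0})>0$ on the support of $\mu_{p,j}^+$.
\end{proposition}

\subsection{The pair estimate}
The absence of differences in $h(\P^\ell)$ enters only through the next result, which we prove in Section \ref{expsec}. There we choose $\sigma\in(0,1)$ with $1/\sigma\le(2k)^{O(1)}$. Put
$$Q=N^\sigma,\qquad R=Q^{1/(200k)},\qquad H=R^{1/(30n)}.$$

\begin{proposition}\label{pair}
Let $N^{1/2}\le L\le N$, let $M\le R$ be divisible by every small prime, and let $s$ be a regular class modulo $M$. For each prime $p\le R$ with $p\nmid M$, let $w_p:\F_p\to[0,\infty)$ have mean $1$, be supported on regular classes, and have nontrivial Fourier coefficients at most $p^{-1/8}$ in size. Suppose that $B_0,B_1\subseteq\Z$ each lie in an interval of length $L$, and that
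$$B_1-B_0\subseteq\big([L,3L]\cap(s+M\Z)\big)\setminus h(\P^\ell).$$
Then
$$\sum_{a_0\in B_0,\,a_1\in B_1}\ \sum_{\substack{q\le R\ \mathrm{squarefree}\\(q,M)=1}}\ \prod_{p\mid q}\big(w_p(a_1-a_0)-1\big)\ll L^2R^{-1/9}.$$
\end{proposition}

\section{Proof of Theorem \ref{main}}\label{mainsec}

\subsection{The iteration lemma and the deduction of Theorem \ref{main}}
Fix $A\subseteq[N]$ with $(A-A)\cap h(\P^\ell)\subseteq\{0\}$. Let $\cS$ be the set of squarefree integers whose prime factors lie in $(P_0,N]$, and put
$$\Omega=\prod_{P_0<p\le N}\F_p,\qquad W=\prod_{p\le P_0}p^{5k},\qquad K=4W^k.$$
We write $y(p)$ for the $p$-coordinate of $y\in\Omega$. For $d\in\N$, let $\mu_d=\bigotimes_p\mu_{p,v_p(d)}$, a reflection positive law on $\Omega^V$.

A \emph{cell} $\cC$ consists of a \emph{level} $d\in W\N$, a half-open real interval $I\subseteq(0,N]$, and a class modulo $\lambda(d)$. We also write $\cC$ for the set of integers in that interval and class. Its \emph{cost} is $\lambda(d)N/|I|$, and all our cells have cost at most $N^{1/4}$. Let $\pi_p(a)=\lfloor a/p^{v_p(\lambda(d))}\rfloor\bmod p$, the first base-$p$ digit of $a$ that the class leaves free. For $q\in\cS$ define
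$$F_{\cC,q}(y)=\frac{\lambda(d)}{|I|}\sum_{a\in A\cap\cC}\ \prod_{p\mid q}\big(p1_{y(p)=\pi_p(a)}-1\big).$$
This depends only on the coordinates $p\mid q$ and has mean zero in each of them. For an \emph{index set} $\cQ\subseteq\cS\cap[1,N^{1/4}]$ put $F_{\cC,\cQ}=\sum_{q\in\cQ}F_{\cC,q}$. The \emph{lift} $F_\cC$ is the case $\cQ=\cS\cap[1,H]$. Let $\cM(t)$ be the supremum of $\|F_\cC\|_{\mu_d}^n$ over cells of cost at most $t$, where $d$ is the level of $\cC$, or $0$ if there are none.

\begin{lemma}\label{iter}
We have $\cM(N^{1/4})\ll N^\eps$. For $1\le t\le H$,
$$\cM(t)\le\frac34\cM(Kt)+\sum_{P_0<r\le H}r^{-2}\cM(Kr^kt)+O(H^{-1/9}).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Define $\beta$ by $K^\beta=8/7$. Then $k\beta\le1/10$, and $1/\beta\le(2k)^{O(1)}$ by Chebyshev's bound. Let $Z=\sup_{1\le t\le N^{1/4}}t^{-\beta}\cM(t)$. For $t>H$ we have $t^{-\beta}\cM(t)\ll H^{-\beta/2}$. For $t\le H$, since $KH^{k+1}\le N^{1/4}$, Lemma \ref{iter} gives
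$$t^{-\beta}\cM(t)\le\frac87\Big(\frac34+\sum_{r>P_0}r^{-3/2}\Big)Z+O(H^{-1/9})\le\frac9{10}Z+O(H^{-1/9}).$$
Hence $Z\ll H^{-\beta/2}$. Some cell of level $W$ with $I=(0,N]$ has $\E F_\cC\ge|A|/N$. By Lemma \ref{chess}, $(|A|/N)^n\le\cM(W^k)\ll H^{-\beta/2}$. Thus $|A|\ll N^{1-c}$ with $c=\sigma\beta/(12000kn^2)$, and $1/c\le(2k)^{O(1)}$.
\end{proof}

\subsection{Moments and truncation}
For coprime $r,q\in\cS$, expanding the product over $p\mid r$ shows that
\begin{equation}\label{fiber}
F^r_{\cC,q}(y):=\sum_{r'\mid r}F_{\cC,r'q}(y)=\frac{\lambda(d)r}{|I|}\sum_{\substack{a\in A\cap\cC\\\pi_p(a)=y(p)\ \forall p\mid r}}\ \prod_{p\mid q}\big(p1_{y(p)=\pi_p(a)}-1\big).
\end{equation}
Here $a$ is confined to one class modulo $\lambda(d)r$. Summing \eqref{fiber} over $q\le T$ coprime to $r$ gives $F_{\cC,\cQ(r,T)}$, where
$$\cQ(r,T)=\{r'q:\ r'\mid r,\ q\in\cS,\ q\le T,\ (q,r)=1\}\supseteq\cS\cap[1,T].$$

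\begin{lemma}\label{moment}
For every cell and index set, $\|F_{\cC,\cQ}\|_{2n}\ll N^\eps$.
\end{lemma}

\begin{proof}
Fix $r\in\cS$ with $r\le N^{1/4}$, fix the coordinates $y(p)$ for $p\mid r$, and let $\E'$ average over the others. In \eqref{fiber}, $a=a_*+\lambda(d)rm$ with $m$ in an interval of length $T=|I|/(\lambda(d)r)\ge N^{1/2}$. For $p\nmid r$, the digit $\pi_p(a)$ is an invertible affine function of $m$ modulo $p$. Parseval's identity and the large sieve \cite[Theorem 7.7]{IK} give
$$\sum_{\substack{q\le N^{1/4}\\(q,r)=1}}\E'|F^r_{\cC,q}|^2\le T^{-2}\sum_{q\le N^{1/4}}\sum_{\substack{b\bmod q\\(b,q)=1}}\Big|\sum_m1_A(a_*+\lambda(d)rm)e(bm/q)\Big|^2\ll1.$$
By M\"obius inversion and the divisor bound,
\begin{equation}\label{cond}
\sum_{q:\,rq\in\cQ}\E'|F_{\cC,rq}|^2\ll N^\eps.
\end{equation}

Now expand $\E F_{\cC,\cQ}^{2n}$. A term $\E\prod_{i\le2n}F_{\cC,q_i}$ vanishes if some prime divides exactly one $q_i$. In the other terms $q_i=\prod_{S\ni i}r_S$, where $S$ runs over subsets of $[2n]$ with $|S|\ge2$ and the $r_S$ are pairwise coprime. Let each variable $\zeta_S$ range over pairs consisting of $r_S\in\cS$ and a point of $\prod_{p\mid r_S}\F_p$, and give such a pair mass $1/r_S$. Let $G_i((\zeta_S)_{S\ni i})$ be the corresponding value of $|F_{\cC,q_i}|$ if $q_i=\prod_{S\ni i}r_S\in\cQ$, and zero otherwise. Then
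$$\E F_{\cC,\cQ}^{2n}\le\int\prod_iG_i\prod_Sd\zeta_S.$$
Apply H\"older's inequality in each variable in turn, taking the smallest sets $S$ first. This bounds the integral by a product of mixed norms of the $G_i$, with exponent $|S|$ in $\zeta_S$.

Read from the outermost variable inward, the reciprocal exponents are nondecreasing and at most $1/2$. They therefore form a convex combination of vectors $(0,\dots,0,\frac12,\dots,\frac12)$, the two constant vectors included. Mixed norms are log-convex in the reciprocal exponents, again by H\"older, so it suffices to treat those vectors. Such a norm is a supremum over the outer variables of an $L^2$ norm in the inner ones. It is $O(N^\eps)$ by \eqref{cond}, since each $q$ has $O(N^\eps)$ factorizations into the inner $r_S$.
\end{proof}

\begin{lemma}\label{trunc}
Let $r\in\cS$, and let $\nu=\bigotimes_p\nu_p$ be a product of laws, with $\nu_p$ mixing for $p\nmid r$. For any cells and index sets, $\Lambda_\nu((F_{\cC_v,\cQ_v}))\ll N^\eps$. Altering the index sets only in elements greater than $T$ changes this quantity by $O(N^\eps(r/T)^{1/8})$.
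\end{lemma}

\begin{proof}
The first claim follows from H\"older's inequality and Lemma \ref{moment}. For the second, by multilinearity it suffices to bound $\Lambda_\nu$ when some $\cQ_v$ lies in $(T,\infty)$. Let $\mathcal E$ be conditional expectation given the entries other than $y_v$. It is a tensor product of contractions that preserve constants and means, and for $p\nmid r$ the factor at $p$ has norm at most $p^{-1/8}$ on functions of mean zero. So the functions $\mathcal EF_{\cC_v,q}$ are orthogonal, with norms at most $(r/q)^{1/8}\|F_{\cC_v,q}\|_2$. Hence $\|\mathcal EF_{\cC_v,\cQ_v}\|_{L^2(\nu)}\ll N^\eps(r/T)^{1/8}$. The product of the other functions has $L^2(\nu)$ norm $O(N^\eps)$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{iter}}
The first assertion is contained in Lemma \ref{trunc}. For the second, let $\cC$ have level $d$, interval $I$ and cost at most $t\le H$. Put $L=|I|/4\ge N^{1/2}$ and $\lambda=\lambda(dW)\le KH$.

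\smallskip\noindent\emph{Step 1: pairing.}
By Lemma \ref{local}(i), there is a multiple $s$ of $\lambda(d)$ that is regular modulo $p^{v_p(\lambda)}$ for every small $p$. Split $\cC$ into cells of level $dW$ whose intervals are the quarters of $I$. These have cost at most $Kt$ by \eqref{lam}. The digits and laws at large primes are unchanged, so $F_\cC$ is the average of their lifts, and $\mu:=\mu_d=\mu_{dW}$.

Match each cell in the first half of $I$ with the cell obtained by adding $2L$ to its interval and $s$ to its class. This is a perfect matching. By the triangle inequality, some matched pair $\cC_0,\cC_1$ satisfies
$$\|F_\cC\|_\mu^n\le\big\|\tfrac12(F_{\cC_0}+F_{\cC_1})\big\|_\mu^n=2^{-n}\sum_{\iota:V\to\{0,1\}}\Lambda_\mu((F_{\cC_{\iota(v)}})).$$
Every term is at most $\cM(Kt)$, by Lemma \ref{chess}. A quarter of the terms have $\iota(v_0)=0$ and $\iota(v_1)=1$. Fix one of these and put $F_v=F_{\cC_{\iota(v)}}$. It suffices to prove
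\begin{equation}\label{goal}
|\Lambda_\mu((F_v))|\le\sum_{P_0<r\le H}r^{-2}\cM(Kr^kt)+O(H^{-1/9}).
\end{equation}
Suppress the index $j=v_p(d)$, and put $\mu^+=\bigotimes_p\mu_p^+$ and $\nu_r=\bigotimes_{p\mid r}\mu_p^-\otimes\bigotimes_{p\nmid r}\mu_p$. Expanding $\bigotimes_p(\mu_p-\delta_p\mu_p^-)$ gives
\begin{equation}\label{ie}
|\Lambda_\mu((F_v))|\le|\Lambda_{\mu^+}((F_v))|+\sum_{1<r\in\cS}r^{-2}|\Lambda_{\nu_r}((F_v))|.
\end{equation}

\smallskip\noindent\emph{Step 2: the exceptional terms.}
By Lemma \ref{trunc}, the terms $r>H$ contribute $O(N^\eps/H)$. For $r\le H$, replace every index set by $\cQ(r,H)$. The total error in \eqref{ie} is $O(N^\eps H^{-1/8})$. Then condition on the coordinates $p\mid r$ of all the entries.

By \eqref{fiber} and \eqref{lam}, the function at $v$ becomes an average, over certain cells $\cC'$ of level $dWr$ and cost at most $Kr^kt$, of
$$\sum_{q\le H,\ (q,r)=1}F_{\cC',q}.$$
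This sum is the average of $F_{\cC'}$ over the coordinates $p\mid r$. On the remaining coordinates $\nu_r$ agrees with $\mu_{dWr}$. So Lemma \ref{chess} bounds the conditional expectation by $\cM(Kr^kt)$ in absolute value.

\smallskip\noindent\emph{Step 3: the main term.}
It remains to show that $\Lambda_{\mu^+}((F_v))\ll H^{-1/9}$. Enlarge the index sets at $v_0$ and $v_1$ to $\cS\cap[1,R]$, with error $O(N^\eps H^{-1/8})$. Expand the other functions into their components, indexed by $q_v\le H$. This gives at most $H^{n-2}$ terms, and we fix one.

Let $r$ be the product of the large primes dividing $\lambda\prod_vq_v$, and put $M=\lambda r\le K^2H^n\le R$. Replace the index sets at $v_0,v_1$ by $\cQ(r,R)$, with error $O(N^\eps(r/R)^{1/8})$. Condition on the coordinates $p\mid r$. This determines the product of the other $n-2$ functions, and that product has $L^1(\mu^+)$ norm $O(N^\eps)$ by Lemma \ref{moment}.

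If $p\nmid r$ is large, then $p\nmid d$ and $\pi_p(a)=a\bmod p$. Let $w_p$ be the density of $y_{v_1}-y_{v_0}$ under $\mu_{p,0}^+$. By Proposition \ref{laws} and Lemma \ref{local}(ii), it meets the hypotheses of Proposition \ref{pair}. Translation invariance gives
$$\int(p1_{y_{v_0}=a_0}-1)(p1_{y_{v_1}=a_1}-1)\,d\mu_{p,0}^+=w_p(a_1-a_0)-1,$$
while each factor alone has mean zero. So by \eqref{fiber}, the conditional expectation of the product of the functions at $v_0,v_1$ is
\begin{equation}\label{edge}
\frac{M^2}{L^2}\sum_{a_0\in B_0,\,a_1\in B_1}\ \sum_{\substack{q\le R\text{ squarefree}\\(q,M)=1}}\ \prod_{p\mid q}\big(w_p(a_1-a_0)-1\big),
\end{equation}
where $B_i=\{a\in A\cap\cC_i:\pi_p(a)=y_{v_i}(p)\text{ for all }p\mid r\}$.

The differences $a_1-a_0$ lie in $[L,3L]$, avoid $h(\P^\ell)$, and lie in a single class modulo $M$. This class is regular at small primes by the choice of $s$. At $p\mid r$ it is $p^{v_p(\lambda)}(y_{v_1}(p)-y_{v_0}(p)+p\Z_p)$, which is regular by the support property of $\mu_p^+$. Proposition \ref{pair} now bounds \eqref{edge} by $O(M^2R^{-1/9})$. Summing over all terms gives
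$$H^{n-2}N^\eps\big(H^{2n}R^{-1/9}+(H^n/R)^{1/8}\big)\ll H^{-1},$$
since $R=H^{30n}$. This proves \eqref{goal}.\qed

\section{Construction of the Tuple Laws}\label{consec}

Here we prove Proposition \ref{laws}. The construction is a version of the one with marked blocks in \cite[Section 3]{O1}, with hexagons as blocks. Put $w=w_{p,j}$. The letter $B$ denotes a quantity at most $(2k)^{O(1)}$ that may change from line to line. We take $C_0$ so large that always $B\le p^{1/100}$.

\subsection{An oriented graph}
For $t\in\Z/6\Z$, put $t^+=t+2$ if $t$ is even and $t^+=t-2$ if $t$ is odd. This map commutes with the three reflections, and $t$ differs from both $t^+$ and $t^{++}$. For $u,v\in V$, write $u\to v$ if at least six coordinates of $v$ are obtained from those of $u$ by $t\mapsto t^+$. This graph has no loops. It has no opposite edges, because any two sets of six coordinates meet. The reflection of each cut is an automorphism. For $U\subseteq V$ and $y\in\F_p^U$, put
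$$w_U(y)=\prod_{u,v\in U,\ u\to v}w(y_v-y_u)\le B.$$

\begin{lemma}\label{count}
We have $|\E w_U-1|\le Bp^{-1/2}$. If $U=U_1\sqcup U_2$, and $\mathcal K(y,y')$ is the product of the factors of $w_U$ that join $U_1$ and $U_2$, then
$$\big|\E f(y)f'(y')(\mathcal K(y,y')-1)\big|\le Bp^{-1/2}\|f\|_2\|f'\|_2$$
for all functions $f$ on $\F_p^{U_1}$ and $f'$ on $\F_p^{U_2}$.
\end{lemma}

\begin{proof}
Replace the factors $w$ by $1$ one at a time. In the error for the edge $u\to v$, fix all variables except $y_u,y_v$. Each other factor depends on at most one of these two, and convolution by $w-1$ has operator norm at most $4kp^{-1/2}$. Now average over the fixed variables and use Cauchy--Schwarz.
\end{proof}

\subsection{A weight on the hexagon}
For a map $\phi$ from $\Z/6\Z$ to a finite set $E$, put $\Pi(\phi)=4^i2^{i'}$, where $\phi$ is constant on $i$ of the six pairs $\{t,t+1\}$ and on $i'$ of the three pairs $\{t,t+3\}$. Given a half $T=\{t,t+1,t+2\}$, identify $\phi$ with the pair $\alpha,\alpha'\in E^3=E^T$ given by $\alpha_s=\phi(t+s)$ and $\alpha'_s=\phi(t-1-s)$ for $s=0,1,2$.

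\begin{lemma}\label{potts}
The matrix $\Pi(\alpha,\alpha')$ is symmetric, and it dominates the identity in the positive semidefinite order.
\end{lemma}

\begin{proof}
Write $[\cdot]$ for an indicator and $\Delta(\alpha)=4^{[\alpha_0=\alpha_1]+[\alpha_1=\alpha_2]}\ge1$. Then
$$\Pi(\alpha,\alpha')=\Delta(\alpha)\Delta(\alpha')\cdot\prod_{s=0}^2\big(1+[\alpha_s=\alpha'_s]\big)\cdot2^{\sum_{s,s'\in\{0,2\}}[\alpha_s=\alpha'_{s'}]}.$$
The middle factor is a tensor product of matrices that dominate the identity. The last is the entrywise exponential of a Gram matrix, so it is positive semidefinite with diagonal at least $1$. By Schur's theorem their entrywise product dominates the identity, and the factors $\Delta$ preserve this.
\end{proof}

\subsection{Proof of Proposition \ref{laws}}
A \emph{pattern} is a set $E\subseteq\Z/6\Z$ with a map $\phi:\Z/6\Z\to E$, of one of two kinds. The \emph{trivial} pattern is the identity map of $\Z/6\Z$, with weight $1$. In the other patterns $E$ is a half, $\phi$ is arbitrary, and the weight is $p^{-2/5}\Pi(\phi)$.

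Choose a pattern $(E_i,\phi_i)$ in each of the eleven coordinates, and put $U=\prod E_i$ and $\phi=\prod\phi_i:V\to U$. Push the measure with density $w_U$ on $\F_p^U$ forward by $y\mapsto y\circ\phi\in\F_p^V$, and multiply it by the eleven weights. The result is translation invariant. Let $\tilde\mu$ be the sum over all choices. Write $\tilde\mu=\tilde\mu^++\tilde\mu^-$, where $\tilde\mu^+$ collects the choices with at most five nontrivial patterns. Normalizing these three measures gives $\mu_{p,j}$ and $\mu_{p,j}^\pm$.

\smallskip\noindent\emph{Mass and support.}
The all-trivial term $\mu^0$ has mass at least $1/2$, by Lemma \ref{count}. The terms with $i$ nontrivial patterns have mass at most $Bp^{-2i/5}$. So $\delta_{p,j}\le Bp^{-12/5}\le p^{-2}$. If at least six patterns are trivial, then $\phi(v_0)\to\phi(v_1)$, which gives the support property.

\smallskip\noindent\emph{Reflection positivity.}
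Consider a cut in the first coordinate, say, with half $T$. Fix the other ten patterns, with product $\phi':(\Z/6\Z)^{10}\to U'$. Let $G$ be a real function on $\F_p^{V_+}$. For $\alpha:T\to E$ and $y\in\F_p^{E\times U'}$, put $G_\alpha(y)=G(y\circ(\alpha\times\phi'))$. Let $\Sigma=\E\,w_{T\times U'}G_{\mathrm{id}}^2$.

Apart from the ten fixed weights, the trivial pattern in the first coordinate contributes $\E f(y)f(y')\mathcal K(y,y')$ to the quadratic form of the cut. Here $f=w_{T\times U'}G_{\mathrm{id}}$, and $\mathcal K$ is the symmetric kernel formed from the edges crossing the cut. By Lemma \ref{count}, this is at least
$$(\E f)^2-Bp^{-1/2}\|f\|_2^2\ge-Bp^{-1/2}\Sigma.$$
By Lemma \ref{potts}, the patterns with a given half $E$ contribute a symmetric form with value
$$p^{-2/5}\,\E\,w_{E\times U'}\sum_{\alpha,\alpha'}\Pi(\alpha,\alpha')G_\alpha G_{\alpha'}\ge p^{-2/5}\,\E\,w_{E\times U'}\sum_\alpha G_\alpha^2.$$
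This is nonnegative for every $E$, and at least $p^{-2/5}\Sigma$ for $E=T$. So the total is nonnegative.

\smallskip\noindent\emph{Mixing.}
Let $\nu$ be $\tilde\mu$ or $\tilde\mu^+$, fix $v$, and let $y'$ denote the entries other than $y_v$. The density of $\mu^0$ is $w_{V\setminus\{v\}}(y')\mathcal K(y_v,y')$. By Lemma \ref{count}, $\|\E_{y_v}\mathcal K-1\|_2\le Bp^{-1/2}$. So the translation invariant set $\mathcal G=\{y':\E_{y_v}\mathcal K\ge1/2\}$ has density at least $1-B/p$. Hence $\nu=1_{\mathcal G}\mu^0+\nu'$, where $\nu'\ge0$ is translation invariant and has mass at most $p^{-1/3}$.

Suppose $\E f=0$, $\|f\|_2=1$ and $\int|G(y')|^2d\nu=1$. Cauchy--Schwarz gives $|\int f(y_v)G\,d\nu'|\le p^{-1/6}$. Put $G'=1_{\mathcal G}w_{V\setminus\{v\}}G$. By the definition of $\mathcal G$, we have $\|G'\|_2^2\le B\int|G|^2d\mu^0\le B$. Therefore
$$\Big|\int_{\mathcal G}f(y_v)G\,d\mu^0\Big|=|\E f(y_v)G'(y')(\mathcal K-1)|\le Bp^{-1/2}.$$
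Since $\nu$ has mass at least $1/2$, its normalization is mixing.\qed

\section{Exponential Sum Estimates}\label{expsec}

In this section we prove Proposition \ref{pair}. Recall \eqref{lead}, put $k_2=\deg g$, and define $X,Y$ by
$$Y=N^{1/(20k^2)},\qquad g_0Y^{k_2}X^{k_1}=L.$$
Then $Y^{9k}\ll X\ll N$. We write $a\lessapprox b$ if $a\le Q^Eb$, with $E\le(2k)^{O(1)}$ independent of $\sigma$. Constants depending on $h$, logarithms and divisor functions are $\lessapprox1$, and so is a product of $(2k)^{O(1)}$ quantities that are $\lessapprox1$. Boundedly many exponents $E\ge1$ occur below. We choose $\sigma$, with $1/\sigma\le(2k)^{O(1)}$, so that $Q^E\le Y^{c_0/100}$ for all of them.

Use the coordinates $u_1=\log(x_1/X)$ and $u_i=\log(x_i/Y)$ for $i\ge2$, with $\bu\in[-7,7]^\ell$. Fix a smooth $\Theta(u_2,\dots,u_\ell)\ge0$ of integral $10^\ell$, supported in a subset of $(0,1)^{\ell-1}$ on which $g(\bx')/(g_0Y^{k_2})\in[1/2,2]$ for large $N$. For $\ell=1$ take $\Theta=10$. On the support of $\Theta$, all derivatives of $h/L$ in $\bu$ are $O(1)$, and
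$$L^{-1}\partial_{u_1}^ih=k_1^i\,\frac{g(\bx')}{g_0Y^{k_2}}\,e^{k_1u_1}+O(Y^k/X)\qquad(i=0,1,2).$$
Fix a smooth $\Psi$, supported in $[1/2,4]$ and equal to $1$ on $[1,3]$. Then
$$\Phi=\Theta\cdot\Psi(h/L)\cdot L^{-1}\partial_{u_1}h$$
is supported in $(-3,3)^\ell$, and a change of variable in $u_1$ gives
\begin{equation}\label{arch}
10^{-\ell}\int\Phi\,e(\beta h)\,d\bu=\int\Psi(t)e(L\beta t)\,dt=:\widehat\Psi(L\beta).
\end{equation}

Fix $r\le R^2$ and $\bb\in((\Z/r\Z)^\times)^\ell$. Let $\fm$ be $\fm_X\otimes\fm_Y^{\otimes(\ell-1)}$ multiplied by $\varphi(r)^\ell1_{\bx\equiv\bb\,(r)}$. By Lemma \ref{weights}, this is a product of probability measures on the primes. For $\xi\in\mathbb Q/\Z$ and a product $\chi(\bx)=\prod_i\chi^{(i)}(x_i)$ of Dirichlet characters, define
$$S(\theta)=\int\Phi\,e(\theta h)\,d\fm,\qquad G(\xi,\chi)=\E\,\overline\chi(\bx)e(\xi h(\bx)),\qquad G(\xi)=G(\xi,1).$$
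The last average uses Haar measure on $\{\bx\in\prod_p\U_p:\bx\equiv\bb\pmod r\}$.

\subsection{Local cancellation}

\begin{lemma}\label{complete}
If $\xi$ has reduced denominator $q$, then $G(\xi,\chi)\ll r^{1/2}q^{-1/(20k)}$, uniformly in $\chi$.
\end{lemma}

\begin{proof}
If $f\in\Z_p[\bx]$ has degree at most $k$ and a nonconstant monomial with unit coefficient, then
\begin{equation}\label{ack}
\E_{\bx\in\Z_p^\ell}\,e(f(\bx)/p^j)\ll_{k,\ell}(j+1)^{\ell-1}p^{-j/k}\ll_{k,\ell}p^{-j/(2k)}.
\end{equation}
This is \cite[Theorem 2.6]{ACK}, and it is trivial for $k=1$.

The average $G(\xi,\chi)$ is a product of local factors $G_p$, each at most $1$ in size. Let $p^j\,\|\,q$ with $j\ge1$, let $p^m\,\|\,r$, and let $\mathcal H=\{\by\in\U_p:\by\equiv\boldsymbol1\pmod{p^m}\}$, a group under coordinatewise multiplication. Then $G_p$ is an average over a coset of $\mathcal H$. Squaring removes the character, and for some unit $a$,
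$$|G_p|^2\le\E_{\by\in\mathcal H}\Big|\E_{\bx}\,e\Big(\frac{a(h(\by\bx)-h(\bx))}{p^j}\Big)\Big|.$$
Let $c\bx^{\bi}$ be a monomial of $h$ of degree $k$. The coefficient of $\bx^{\bi}$ in $h(\by\bx)-h(\bx)$ is $c(\by^{\bi}-1)$. For $1\le i\le k$, a unit has at most $2k$ $i$-th roots modulo a prime power. So $v_p(\by^{\bi}-1)\ge j/2$ with probability $O(p^{m-j/2})$.

Consider any other $\by$. If $m\ge1$, substitute $\bx=\bb+p^m\bz$ and apply \eqref{ack}. The inner average is $O(p^{m/2-j/(4k)})$. If $m=0$, splitting into classes modulo $p$ gives $O(p^{1/2-j/(4k)})$, while completing the average to $\Z_p^\ell$ gives $O(p^{-1}+p^{-j/(4k)})$. Use the first bound for $j>4k$ and the second otherwise. In all cases $|G_p|^2\ll p^{m-j/(8k)}$. Multiply over $p\mid q$, and absorb the constants into $q^\eps$.
\end{proof}

\subsection{Major arc estimate}

\begin{lemma}\label{major}
Let $\theta=\xi+\beta$, where $\xi$ has reduced denominator $q\lessapprox1$ and $L|\beta|\lessapprox1$. If $q\le Q^{1/2}$ and $L|\beta|\le Q^{1/4}$, then $S(\theta)=G(\xi)\widehat\Psi(L\beta)+O(1/N)$. Otherwise $S(\theta)\ll R^{-4}$.
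\end{lemma}

\begin{proof}
On the support of $\fm_X\otimes\fm_Y^{\otimes(\ell-1)}$ we have the expansions
$$\varphi(r)^\ell1_{\bx\equiv\bb\,(r)}e(\xi h(\bx))=\sum_{\chi\bmod qr}G(\xi,\chi)\chi(\bx),\qquad\Phi\,e(\beta h)=\sum_{\bj\in\Z^\ell}J(\bj)e(\bj\cdot\bu/10).$$
The second is valid because a function supported in $(-3,3)^\ell$ agrees on $[-7,7]^\ell$ with its periodization modulo $10$. Put $T=1+L|\beta|$. The second derivative test in $u_1$ gives $J(\bj)\ll T^{-1/2}$. Repeated integration by parts shows that the terms with $\|\bj\|_\infty>Q^{1/8}T$ contribute $O(1/N)$ to $S(\theta)$. Thus
$$S(\theta)=\sum_{\chi\bmod qr}\ \sum_{\|\bj\|_\infty\le Q^{1/8}T}G(\xi,\chi)J(\bj)\,\fm_X(\psi_1)\prod_{i\ge2}\fm_Y(\psi_i)+O(1/N),$$
where $\psi_i$ is the twisted character given by $\chi^{(i)}$ and $j_i$. Its height is at most $2qrQ^{1/8}T\le Y^{c_0}$.

In the first case of the lemma all these heights are at most $Q$. By Lemma \ref{weights} only the trivial term survives, and \eqref{arch} evaluates it. In the second case, Lemma \ref{complete} gives $G(\xi,\chi)J(\bj)\ll RQ^{-1/(40k)}+Q^{-1/8}\ll R^{-4}$. The remaining factors have absolute sum at most $3^\ell$, by Lemma \ref{weights}.
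\end{proof}

\subsection{Minor arc estimate}
The next two lemmas are of a standard kind, going back to Vinogradov. We prove them in order to control the dependence on $k$. In both, $1\le j\le k$, and $f$ is a real polynomial of degree at most $j$ in which $t^j$ has coefficient $\alpha$. We write $\|\cdot\|$ for distance to the nearest integer, and $q$ is always a positive integer.

\begin{lemma}\label{rec}
Suppose $\delta T^j\lessapprox1$, and $\|f(t)\|\le\delta$ for $\gtrapprox T$ integers $t$ in an interval of length $T$. Then either $T\lessapprox1$, or $\|q\alpha\|\lessapprox\delta T^{-j}$ for some $q\lessapprox1$.
\end{lemma}

\begin{proof}
Unless $T\lessapprox1$, there are such integers $t_0<\dots<t_j$ with $t_j-t_0\lessapprox1$. Translate so that $t_0=0$, and put $q=\prod_{i<i'}(t_{i'}-t_i)\lessapprox1$. Lagrange interpolation writes $qf$ as an integer polynomial plus a polynomial $f_1$ with coefficients of size $\lessapprox\delta$. So $|f_1|\lessapprox1$ on the interval, and for some integer $m$ we have $|f_1(t)-m|\le q\delta$ for $\gtrapprox T$ integers $t$. Unless $T\lessapprox1$, some $j+1$ of these have mutual distances $\gtrapprox T$. Interpolating at those points shows that the coefficient of $t^j$ in $f_1$ has size $\lessapprox\delta T^{-j}$.
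\end{proof}

\begin{lemma}\label{weyl}
If $|\sum_{p\in I}e(f(p))\log p|\gtrapprox X$ for an interval $I\subseteq[1,e^7X]$, then $\|q\alpha\|\lessapprox X^{-j}$ for some $q\lessapprox1$.
\end{lemma}

\begin{proof}
For $j\ge2$, $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$, the sum of $e(f(t))$ over $T$ consecutive integers is
$$\ll T^{1+\eps}(q^{-1}+T^{-1}+qT^{-j})^{1/(j(j-1))}.$$
This is Weyl's inequality for $j=2$, and \cite[Theorem 5]{Bou}, a consequence of \cite{BDG}, for $j\ge3$. Dirichlet's approximation theorem, or a geometric series when $j=1$, now gives the following for $X^{1/4}\le T\ll X$:
\begin{equation}\label{inv}
\Big|\sum_{t\in I'}e(f(t))\Big|\gtrapprox T\text{ for an interval with }|I'|\le T\quad\Longrightarrow\quad\|q\alpha\|\lessapprox T^{-j}\text{ for some }q\lessapprox1.
\end{equation}
Apply Vaughan's identity \cite[Section 13.4]{IK} with both parameters $X^{1/3}$. After dyadic decomposition and partial summation, one of two cases holds.

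In the first case, $\sum_{T<m\le2T}|\sum_{t\in I_m}e(f(mt))|\gtrapprox X$, where $1/2\le T\le X^{1/3}$ and the $I_m$ are intervals of length $O(X/T)$. By \eqref{inv} and the pigeonhole principle, a single $q\lessapprox1$ satisfies $\|q\alpha m^j\|\lessapprox(T/X)^j$ for $\gtrapprox T$ values of $m$. If $T\lessapprox1$, the denominator $qm^j$ will do. Otherwise apply Lemma \ref{rec}.

In the second case,
$$\Big|\sum_{T<m\le2T}\ \sum_{T'<t\le2T'}a_mb_t1_I(mt)e(f(mt))\Big|\gtrapprox X,$$
where $|a_m|,|b_t|\le1$, $X^{1/4}\le T\le T'$ and $X\lessapprox TT'\ll X$. By Cauchy--Schwarz in $t$, there is an $m_0$ such that, for $\gtrapprox T$ values of $m$, the sum of $e(f(mt)-f(m_0t))$ over a subinterval of $(T',2T']$ has size $\gtrapprox T'$. By \eqref{inv}, a single $q\lessapprox1$ satisfies $\|q\alpha(m^j-m_0^j)\|\lessapprox T'^{-j}$ for $\gtrapprox T$ values of $m$. Lemma \ref{rec} finishes the proof.
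\end{proof}

\begin{lemma}\label{minor}
If $|S(\theta)|\ge1/Q$, then $\|q\theta\|\lessapprox1/L$ for some $q\lessapprox1$.
\end{lemma}

\begin{proof}
The integral over $x_1$ has size $\gg1/Q$ for a set of $\bx'$ of measure $\gg1/Q$. For such $\bx'$, expand the weight of $\fm_X$ into twisted characters. Expand each Dirichlet character, together with the congruence condition, into additive characters to a modulus at most $rQ^3$. Remove the smooth factors by partial summation. We obtain
$$\Big|\sum_{p\in I}e(\theta h(p,\bx')+\xi p)\log p\Big|\gtrapprox X$$
for some interval $I$ and some rational $\xi$ with denominator $\lessapprox1$. By Lemma \ref{weyl} and the pigeonhole principle, a single $q\lessapprox1$ satisfies
\begin{equation}\label{many}
\|q\theta g(\bx')\|\lessapprox X^{-k_1}
\end{equation}
on a set of $\bx'$ of measure $\gtrapprox1$. If $k_2=0$, we are done.

Otherwise choose a monomial of $g$ of degree $k_2$. It involves $\ell'\le k$ variables. Fix the remaining variables so that \eqref{many} still holds with probability $\gtrapprox1$. Each factor of $\fm$ has atoms of mass $\lessapprox1/Y$. Since $\ell'\le k$, it follows that \eqref{many} holds at $\gtrapprox Y^{\ell'}$ integer points of $[1,e^7Y]^{\ell'}$.

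The degree $k_2$ form of the restricted $g$ is nonzero and does not depend on the values fixed. Choose an integer vector at which it takes a value $c\ne0$, depending only on $h$. The integer points of the box are covered by $O(Y^{\ell'-1})$ progressions with this step and of length $O(Y)$, so one of them contains $\gtrapprox Y$ of our points. Along it, $q\theta g$ is a polynomial with leading coefficient $cq\theta$. Since $Y^{k_2}\le X$, Lemma \ref{rec} gives $q'\lessapprox1$ with $\|q'cq\theta\|\lessapprox X^{-k_1}Y^{-k_2}\ll1/L$.
\end{proof}

\subsection{Proof of Proposition \ref{pair}}
Let $\mathcal F$ be the set of $\xi\in\mathbb Q/\Z$ with denominator at most $Q^{1/2}$, and put
$$S^*(\theta)=\frac1L\sum_{m\in\Z}\Psi(m/L)\sum_{\xi\in\mathcal F}G(\xi)e(m(\theta-\xi)),\qquad\Gamma(\theta)=\frac1{L^2}\sum_{a_0\in B_0,\,a_1\in B_1}e(-\theta(a_1-a_0)).$$
By Poisson summation, $S^*(\xi+\beta)=G(\xi)\widehat\Psi(L\beta)+O(1/N)$ for $\xi\in\mathcal F$ and $L|\beta|\le Q^{1/4}$, and $S^*=O(1/N)$ elsewhere. So Lemmas \ref{major} and \ref{minor} give $\|S-S^*\|_\infty\ll R^{-4}$.

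Since $B_1-B_0$ avoids $h(\P^\ell)$, we have $\int_0^1S\Gamma=0$. Since it lies in $[L,3L]$, we have $L\int_0^1S^*\Gamma=\sum_{\xi\in\mathcal F}G(\xi)\Gamma(\xi)$. Cauchy--Schwarz and Parseval give $L\int_0^1|\Gamma|\ll1$. Hence
\begin{equation}\label{orth}
\sum_{\xi\in\mathcal F}\widehat\nu(\xi)\Gamma(\xi)\ll R^{-4},\qquad\text{where }\widehat\nu(\xi)=\int_{\widehat\Z}e(\xi t)\,d\nu(t),
\end{equation}
whenever $\nu$ is the image under $h$ of Haar measure on a class of $\prod_p\U_p$ to a modulus at most $R^2$. The same then holds for convex combinations of such measures.

Let $\omega_M$ be Haar measure on the class of $s$ in $\prod_{p\mid M}\Z_p$, and let $\omega_p$ be the measure on $\Z_p$ with density $w_p$. With $\rho_p$ as in Lemma \ref{local}, consider the signed measure
$$\nu=\sum_{\substack{d\le R\text{ squarefree}\\(d,M)=1}}\omega_M\otimes\bigotimes_{p\mid d}(\omega_p-\rho_p)\otimes\bigotimes_{p\nmid dM}\rho_p.$$
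It expands into at most $R^2$ probability measures with signs. By the definition of regularity, \eqref{orth} applies to each, with modulus $dM\le R^2$. So $\sum_{\xi\in\mathcal F}\widehat\nu(\xi)\Gamma(\xi)\ll R^{-2}$.

The coefficient $\widehat\nu(\xi)$ vanishes unless $\xi=b/M+\xi'$, where $\xi'$ has reduced denominator $q$ coprime to $M$. In that case let $q^*$ be the product of the primes dividing $q$, and let $\xi_p$ be the $p$-part of $\xi'$. Since $\omega_p-\rho_p$ has total mass zero,
$$\widehat\nu(\xi)=e(bs/M)\sum_{d\mid q^*,\ d\le R}\ \prod_{p\mid d}\big(\widehat\omega_p(\xi_p)-\widehat\rho_p(\xi_p)\big)\prod_{p\mid q^*/d}\widehat\rho_p(\xi_p).$$
If $q^*>R$, this has size at most $\prod_{p\mid q}3p^{-1/8}\le R^{-1/9}$, because all these primes are large. The large sieve gives $\sum_{\xi\in\mathcal F}|\Gamma(\xi)|\ll1$, so such $\xi$ contribute $O(R^{-1/9})$.

If $q^*\le R$, then $\widehat\nu(\xi)=e(bs/M)\prod_{p\mid q}\widehat\omega_p(\xi_p)$, which vanishes unless $q$ is squarefree. All $\xi$ with $q\le R$ belong to $\mathcal F$, since $MR\le Q^{1/2}$. As $a_1-a_0\equiv s\pmod M$, Fourier inversion shows that these $\xi$ contribute exactly $M/L^2$ times the sum in Proposition \ref{pair}. That sum is therefore $O(L^2R^{-1/9})$.\qed

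\section{Proof of Theorem \ref{lower}}\label{lowsec}

\subsection{The polynomial}
Let $m$ be the largest integer with $\ell m\lceil m^{1/\ell}\rceil\le k$, so that $m\asymp_\ell k^{\ell/(\ell+1)}$. Put $b=\lceil m^{1/\ell}\rceil$. For large $k$ we have $2\le b\le m/2$. Let $\mathcal T$ be the set of primes in $(m/2,m]$, and choose distinct points $\by_p=(y_{p,1},\dots,y_{p,\ell})\in[b]^\ell$ for $p\in\mathcal T$. Define
$$f(\bx)=\sum_{p\in\mathcal T}\Big(\sum_{i=1}^\ell(x_i-y_{p,i})^{p-1}\Big)\prod_{i=1}^\ell\prod_{\substack{a\in[b]\\a\ne y_{p,i}}}(x_i-a)^m+\sum_{i=1}^\ell x_i^{k-bm}\prod_{a\in[b]}(x_i-a)^m.$$
The first sum has degree less than $k$, so the top-degree form of $f$ is $\sum_ix_i^k$. Also $f$ vanishes on $[b]^\ell$. At $\by_p$, every summand except the one indexed by $p$ vanishes to order at least $m\ge p$. Hence
\begin{equation}\label{jet}
f(\by_p+\bx)=\gamma_p\sum_ix_i^{p-1}+\text{terms of degree at least }p,
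\end{equation}
where $p\nmid\gamma_p$ because $b<p$.

Put $M=\prod_{p\in\mathcal T}p$, choose $\bz\in\Z^\ell$ with $\bz\equiv\by_p+(p,\dots,p)\pmod{p^2}$ for all $p\in\mathcal T$, and let
$$h(\bx)=f(\bz+M\bx).$$
This is Deligne of degree $k$. For $p\in\mathcal T$ it has the root $(\by_p-\bz)/M\in\U_p$. For any other $p$, choose $\by\in\{1,2\}^\ell$ differing from $\bz$ modulo $p$ in every coordinate. Then $(\by-\bz)/M\in\U_p$ is a root. So $h$ is $\P$-intersective.

Let $\bx\in\Z^\ell$ with $h(\bx)\ne0$, and let $p\in\mathcal T$. Then $\bz+M\bx-\by_p=p^t\bu$ with $t\ge1$ and $\bu\not\equiv\boldsymbol0\pmod p$. By \eqref{jet} and Fermat's little theorem,
\begin{equation}\label{digit}
\gamma_p^{-1}h(\bx)\equiv sp^{t(p-1)}\pmod{p^{t(p-1)+1}}\qquad\text{for some }1\le s\le\ell.
\end{equation}

\subsection{The set}
Let $J$ be the largest integer with $N_0:=\prod_{p\in\mathcal T}p^{(p-1)J}\le N$. Then $N_0\gg_hN$, and $J\ll m^{-2}\log N$ with an absolute constant. For $a\in[N_0]$ and $0\le t<J$, let $d_{p,t}(a)$ be the digit in position $t(p-1)$ of $\gamma_p^{-1}a\in\Z_p$. Call $a$ \emph{admissible} if $d_{p,t}(a)<p-\ell$ for all $p\in\mathcal T$ and $t<J$. By the Chinese remainder theorem, the number of admissible $a$ is
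$$N_0\prod_{p\in\mathcal T}(1-\ell/p)^J\ge2^{-J}N_0,$$
since $\sum_{p\in\mathcal T}1/p\ll1/\log m$. Define the ranks
$$\varrho_p(a)=\sum_{t<J}d_{p,t}(a)m^{J-1-t},\qquad\varrho(a)=\sum_{p\in\mathcal T}\varrho_p(a)<m^{J+1}.$$

Suppose that $a,a'$ are admissible and $a'-a=h(\bx)\ne0$. Fix $p\in\mathcal T$, and take $t,s$ from \eqref{digit}. If $t\ge J$, then $\varrho_p(a')=\varrho_p(a)$. If $t<J$, then the earlier digits agree, and admissibility gives $d_{p,t}(a')=d_{p,t}(a)+s$. In that case $\varrho_p(a')>\varrho_p(a)$. This second case occurs for some $p$, because $N_0\nmid a'-a$. Thus $\varrho(a')>\varrho(a)$.

So the admissible integers with the most popular value of $\varrho$ form a set with no nonzero difference in $h(\Z^\ell)$. Its size is at least $N_0/(m(2m)^J)\gg_hN^{1-c}$, where $c\ll m^{-2}\log m\ll_\ell k^{-2\ell/(\ell+1)}\log k$.\qed

\end{document}
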